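# The anyons of a two-dimensional gapped ground state form a modular tensor category

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a translation-invariant thermodynamic limit of unique, uniformly gapped ground states on $\mathbb Z^2$ satisfies approximate Haag duality and has finitely many irreducible superselection sectors. These sectors form a unitary modular tensor category. Its total quantum dimension is bounded in terms of the local dimension, the range and strength of the interaction, and the gap. We do not assume exact solvability, frustration freeness or a Markov property. The proof applies to every periodic infinite-volume gapped ground state that obeys an area law to leading order.

## 1. Results

Naaijkens [N11] showed that the cone-localized excitations of the toric code form the modular category $\operatorname{Rep}\mathcal D(\mathbb Z_2)$. The general problem behind this computation is to derive the anyon picture of [Ki] from a spectral gap: finitely many particle types, each with an antiparticle, and a non-degenerate braiding.

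### Setting

Each site of $\mathbb Z^2$ carries $\mathbb C^q$. Write $\mathfrak A_X$ for the quasi-local algebra of the sites in $X$, and $\mathfrak A=\mathfrak A_{\mathbb Z^2}$. Let $H=\sum_Z\Phi(Z)$ be a Hamiltonian with $\|\Phi(Z)\|\le J$ and range $r$. A state $\omega$ is a *gapped ground state* if, for some $\gamma>0$,
$$\omega(a^*[H,a])\ge\gamma\big(\omega(a^*a)-|\omega(a)|^2\big)\quad\text{for all local }a. \tag{G}$$
Equivalently, the Hamiltonian in the GNS representation $(\mathcal H,\Omega)$ is at least $\gamma(1-|\Omega\rangle\langle\Omega|)$. Such a state is pure. We regard $\mathfrak A$ as acting on $\mathcal H$ and put $\mathcal R_X=\mathfrak A_X''$.

Let $S(X)$ be the entropy of $\omega$ on a finite set $X$. Let $Q^{+w}$ be the set of sites within sup-distance $w$ of $Q$. Our *area law* is the following condition, uniformly over squares $Q$ of side $n$, for each fixed $\epsilon>0$:
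$$S(Q)\le C_0n,\qquad S(Q)+S(Q^{+\epsilon n})-S(Q^{+\epsilon n}\setminus Q)=o(n). \tag{AL}$$
The second part says that, to leading order, the two boundaries of a frame contribute separately to its entropy. By *the data* we mean $q,r,J,\gamma,C_0$ and the rates of convergence in (AL).

A *cone* is an open wedge with angle in $(0,2\pi)$. A *sector* is a representation of $\mathfrak A$ whose restriction to $\mathfrak A_{\Lambda^c}$ is unitarily equivalent to that of the GNS representation, for every cone $\Lambda$. By [L+, Theorem 2.5], Ogata's *approximate Haag duality* is equivalent to:

**(HD)** For each apex and axis, $\mathcal R_{\Lambda^c}'=\mathcal R_\Lambda$ for all but countably many opening angles.

Call $\omega$ *periodic* if it is invariant under a finite-index subgroup of the translations.

**Theorem 1.** *Let $\omega$ satisfy* (G) *and* (AL).

(a) **Split property.** *If two cones have the same apex and disjoint closed arcs of directions, there is a type I factor $\mathcal F$ with $\mathcal R_{\Lambda_1}\subset\mathcal F\subset\mathcal R_{\Lambda_2}'$.*

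(b) **Finite index.** *Cut the plane into wedges by $m$ rays from one point, and let $X$ be a union of wedges. The index of $\mathcal R_X\subset\mathcal R_{X^c}'$ is bounded in terms of $m$ and the data.*

(c) **Duality.** *If $\omega$ is periodic, then* (HD) *holds.*

(d) **Modularity.** *Suppose* (HD) *holds. Then there are finitely many classes $\rho_i$ of irreducible sectors, and every sector is a direct sum of irreducible ones. The finite direct sums form a unitary modular tensor category. Moreover, $\sum_i d(\rho_i)^2$ equals the index in* (b) *for two non-adjacent wedges out of four, for almost every choice of the four directions at a fixed apex outside $\mathbb Z^2$.*

Call a state a *uniformly gapped limit* if it is a weak$^*$ limit of unique ground states of Hamiltonians on finite domains increasing to $\mathbb Z^2$, with fixed $q,r,J$ and gap at least $\gamma$. Here the range is measured in the graph metric of the domain. Arbitrary boundary terms obeying these bounds are allowed. The recent area law of [OA1] verifies (AL) for such states, which gives the following.

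**Corollary 2.** *Let $\omega$ be a periodic uniformly gapped limit. Then $\omega$ satisfies approximate Haag duality, and the finite direct sums of its irreducible sectors form a unitary modular tensor category with*
$$\sum_i d(\rho_i)^2\le C(q,r,J,\gamma).$$
*The same holds if $\omega$ is periodic and $\omega\otimes\omega'$ is a uniformly gapped limit for some state $\omega'$.*

The last sentence accommodates systems without a gapped edge, since a gapped system on a sphere can be flattened into two layers.

Theorem 1 is independent of [OA1]. We do not derive (AL) from the infinite-volume condition (G) alone.

### Previous results and what is new

The best general theorem is Ogata's [O]. It *assumes* approximate Haag duality and shows that the sectors of a gapped ground state form a braided $C^*$-tensor category, which is an invariant of the phase. It does not give finiteness, conjugates or non-degeneracy. Naaijkens [N13] bounded the number of sectors by the two-cone index, assuming duality and a split property. That index was not known to be finite in general.

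For topologically ordered states, duality was known for commuting-projector models [N12, OPR, NPW], for states obeying the entanglement bootstrap axioms [KO], and, in approximate form, throughout their phases. The category has been computed for quantum double and Levin–Wen models [N11, BHNV, BK]. Liu and van Luijk [LvL] characterized duality by an entropy condition.

Both restrictions in (c) are needed. Without periodicity, a single non-abelian anyon violates (HD) [WW]. Exceptional angles occur already in the cluster state [L+].

To my knowledge, all four parts of Theorem 1 are new in this generality. The proof has three new steps.

1. An entropy error $o(n)$ improves itself to $O(1)$ (Theorem 6). The scheme of adding cells and filtering one annulus at a time is adapted from [OA2, §3]. There the regions must stay a distance of order $\log L$ apart, where $L$ is the system size. Our bound has no such restriction, so it applies to infinite cones.
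2. Periodicity would reproduce any persistent failure of duality arbitrarily many times, contradicting this bound (§4.4).
3. The two-cone subfactor defines a sector that contains all anyons (Lemma 12). This gives a lattice version of the Kawahigashi–Longo–Müger theorem [KLM] without the modular PCT symmetry used there. A related construction for conformal nets appears in [BDH].

## 2. Entropy estimates

In §§2–4, constants depend only on the data and on the parameters named in each statement.

For finite $N$ and any disjoint $X$, let $S(N|X)$ be the infimum of $S(N\cup X_0)-S(X_0)$ over finite $X_0\subset X$. For any disjoint $X,Y$, let $I(X:Y)$ be the supremum of the mutual information over finite subsets.

We use the chain rule and the standard consequences of strong subadditivity. In particular, for disjoint sets with $N$ and $Z$ finite,
$$S(N|B)+S(N|D)\ge0,\qquad I(X\cup Z:Y)\le I(X:Y)+2S(Z). \tag{1}$$
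Purity and martingale convergence of relative entropy [OP] give, for finite $X\subset F$,
$$I(X:F^c)=S(X)+S(F)-S(F\setminus X). \tag{2}$$
Thus the second part of (AL) reads $I(Q:(Q^{+\epsilon n})^c)=o(n)$.

We also use three finite-dimensional facts. Write $F(\rho,\sigma)=\|\rho^{1/2}\sigma^{1/2}\|_1$.

- **(E1)** $F(\rho,\sigma)\ge\operatorname{tr}\rho^{1/2}\sigma^{1/2}\ge e^{-D(\rho\|\sigma)/2}$, and $\|\rho-\sigma\|_1\le2\sqrt{1-F(\rho,\sigma)^2}$.
- **(E2)** $|S_\rho(K|W)-S_\sigma(K|W)|\le C(1+|K|)\|\rho-\sigma\|_1^{1/2}$, where $|K|$ is the number of sites in $K$ [W].
- **(E3)** For every state $\rho_{NBE}$ there is a channel $T:B\to BE$ with $F(\rho_{NBE},T(\rho_{NB}))\ge e^{-I(N:E|B)/2}$ [FR].

**Lemma 3.** *Let $N$ be finite, and let $P_1,\dots,P_m$ be disjoint finite sets with union $P$. Let $N,B,D$ be disjoint, and suppose each $P_i\setminus N$ lies in $B$ or in $D$. Then*
$$S(N|B)+S(N|D)\le I(N\setminus P:N^c)+I(N:(N\cup P)^c)+T,$$
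*where $T=\sum_iS(P_i)-S(P)=\sum_iI(P_i:\bigcup_{j<i}P_j)$.*

*Proof.* Put $U_i=P_i\cap N$ and $V_i=P_i\setminus N$, with unions $U$ and $V$. By strong subadditivity,
$$I(N:B)\ge S(V\cap B)-\sum_{V_i\subset B}S(V_i|U_i),$$
and likewise for $D$. Adding these and using subadditivity gives
$$I(N:B)+I(N:D)\ge S(V)+S(U)-\sum_iS(P_i)=I(U:V)-T.$$
On the other hand, (2) and the triangle inequality $S(P)\le S(N\setminus P)+S(N\cup P)$ give
$$I(N\setminus P:N^c)+I(N:(N\cup P)^c)\ge2S(N)-I(U:V).$$
Since $S(N|B)=S(N)-I(N:B)$, the two bounds prove the lemma. ∎

Tile $\mathbb Z^2$ by square *cells* of side $\ell$. Let $\Delta(\ell)$ be the supremum of $S(N|B)+S(N|D)$ over cells $N$ and partitions of its eight neighbouring cells into $B$ and $D$.

**Lemma 4.** *We have $\Delta(\ell)=o(\ell)$. If $X$ is a finite union of cells not containing the cell $N$, and the finite set $Y$ avoids $X$, $N$ and the neighbours of $N$, then*
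$$I(X\cup N:Y)\le I(X:Y)+\Delta(\ell). \tag{3}$$

*Proof.* Choose coordinates with $N=[0,\ell)^2$. Fix a small $\epsilon>0$ and put $w=\lceil\epsilon\ell\rceil$. Let
$$P_1=[2w,\ell-2w)\times[5w-\ell,w).$$
This square overlaps the bottom of $N$ to depth $w$. Let $P_2,P_3,P_4$ be the corresponding squares on the other sides. Each $P_i\setminus N$ lies in one neighbouring cell. The $P_i$ are more than $w$ apart, so $T=o(\ell)$ by (AL).

The set $N\setminus P$ consists of $[w,\ell-w)^2$ and 12 squares of side $w$. The set $(N\cup P)^c$ lies in the union of $(N^{+w})^c$ and 20 such squares. Lemma 3, (1) and (AL) give $\Delta(\ell)\le64C_0w+o(\ell)$. Since $\epsilon$ is arbitrary, $\Delta(\ell)=o(\ell)$.

For (3), let $B$ consist of the neighbours of $N$ that lie in $X$, and $D$ of the others. The increase in mutual information is
$$S(N|X)-S(N|X\cup Y)\le S(N|B)+S(N|D),$$
by strong subadditivity and (1). ∎

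## 3. Regions that meet only at corners share bounded information

Distances are now Euclidean. Write $\omega_X$ for the density matrix of $\omega$ on $X$.

**Lemma 5.** *There are $C,p>0$ with the following property. Let $X,Y$ be finite with $\operatorname{dist}(X,Y)>r$, and let $X_0\subset X$ and $Y_0\subset Y$. Put*
$$\eta=\sum_{u\in X_0\cup Y_0}\ \sum_{z\notin X\cup Y}e^{-|u-z|}.$$
*Then*
$$\|\omega_{X_0\cup Y_0}-\omega_{X_0}\otimes\omega_{Y_0}\|_1\le Ce^{I(X:Y)/2}\eta^p.$$

*Proof.* We may assume $0<\eta<1$. Put $\rho=\omega_{X\cup Y}$ and $\sigma=\omega_X\otimes\omega_Y$. Let $a\in\mathfrak A_{X_0\cup Y_0}$ be self-adjoint with $\|a\|\le1$.

Let $\tau$ be the full dynamics, and $\tau^0$ the dynamics of the terms contained in $X$ or in $Y$. Every other term meeting $X\cup Y$ contains a site outside $X\cup Y$. Duhamel's formula and the Lieb–Robinson bound [NOS] therefore give
$$\|\tau_t(a)-\tau_t^0(a)\|\le C\eta e^{v|t|} \tag{4}$$
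for some $v>0$.

Put $t_0=(2v)^{-1}\log(1/\eta)$. Let $f$ be the centred Gaussian density of variance $t_0/\gamma$, and set
$$b=\int f(t)\tau^0_t(a)\,dt\in\mathfrak A_{X\cup Y}.$$
By the gap, $\int f(t)\tau_t(a)\Omega\,dt$ is within $e^{-\gamma t_0/2}$ of $\rho(a)\Omega$. The mass of $f$ outside $[-t_0,t_0]$ is at most $2e^{-\gamma t_0/2}$. With (4), we obtain
$$\|(b-\rho(a))\rho^{1/2}\|_2\le C\eta^p,\qquad p=\min\{1/2,\ \gamma/(4v)\}.$$

Now take two copies of the system, placing $X$ in the first and $Y$ in the second. The state $\omega\otimes\omega$ has gap $\gamma$ and marginal $\sigma$ on these sites. Estimate (4) holds for the doubled dynamics with the same $\tau^0$. Hence the same operator $b$ satisfies $\|(b-\sigma(a))\sigma^{1/2}\|_2\le C\eta^p$. By Cauchy–Schwarz,
$$|\rho(a)-\sigma(a)|\operatorname{tr}\rho^{1/2}\sigma^{1/2}
=\Big|\operatorname{tr}\rho^{1/2}\big[(b-\sigma(a))-(b-\rho(a))\big]\sigma^{1/2}\Big|\le2C\eta^p.$$
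Apply (E1), with $D(\rho\|\sigma)=I(X:Y)$. ∎

**Theorem 6.** *Let $\Sigma\subset\mathbb R^2$ be a nonempty set of at most $m$ points, let $d(x)=\operatorname{dist}(x,\Sigma)$, and let $0<\kappa\le1$. Suppose $X,Y\subset\mathbb Z^2$ are disjoint and*
$$|x-y|\ge\kappa\,d(x)\qquad(x\in X,\ y\in Y).$$
*Then $I(X:Y)\le K(m,\kappa)$. The sets may be infinite, and the constant does not depend on the positions of the points of $\Sigma$.*

*Proof.* It suffices to treat finite $X,Y$. Put $c=\kappa/15$. Since $d(y)\le d(x)+|x-y|$, the hypothesis implies
$$|x-y|\ge5c\,(d(x)+d(y)). \tag{5}$$

For dyadic $s$ and a point $x$ with $d(x)>s$, put $w_s(x)=c\sqrt{s\,d(x)}$. Then $cs\le w_s(x)\le c\,d(x)$. Define
$$X_s=\bigcup_{x\in X,\ d(x)>s}\{z\in\mathbb Z^2:|z-x|\le w_s(x)\},$$
and define $Y_s$ likewise. Put $I_s=I(X_s:Y_s)$. Since $X$ is finite, $I_s=0$ for large $s$.

We claim that there are $s_0,C,c'>0$, independent of $X,Y$ and the positions of the points of $\Sigma$, such that
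$$s\ge s_0,\quad I_{2s}\le1\quad\Longrightarrow\quad I_s\le I_{2s}+Cs^2e^{-c's}. \tag{6}$$

*Adding cells.* Use cells of side $\ell=\lfloor cs/20\rfloor$, whose diameter is at most $cs/10$. Let $\widetilde X$ be the union of the cells meeting a ball of radius $1.2\,w_s(x)$ about some $x\in X$ with $d(x)>s$. Define $X'$ in the same way, using only the points with $d(x)>2s$. Define $\widetilde Y$ and $Y'$ likewise.

Each of these cells lies within $1.3\,w_s(x)$ of the corresponding point $x$. Since $1.3<\sqrt2$,
$$X'\subset X_{2s},\qquad X_s\subset\widetilde X,$$
and similarly for $Y$. By (5), $\operatorname{dist}(\widetilde X,\widetilde Y)>7cs$.

The sets $\widetilde X\setminus X'$ and $\widetilde Y\setminus Y'$ lie within distance $3s$ of $\Sigma$. Together they contain at most $M=M(m,\kappa)$ cells. Adding these cells one at a time, (3) gives
$$I(\widetilde X:\widetilde Y)\le1+M\Delta(\ell)=o(s). \tag{7}$$

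*Filtering.* Apply Lemma 5 to $X_s\subset\widetilde X$ and $Y_s\subset\widetilde Y$. Suppose $u$ lies in the ball of radius $w_s(x)$ about $x$. Then $u$ is at distance at least $0.2\,w_s(x)$ from the complement of $\widetilde X\cup\widetilde Y$. Also $d(u)\le2d(x)$, so
$$w_s(x)\ge c\max\{s,\sqrt{d(u)/2}\}.$$
Consequently, for some $c_1>0$,
$$\eta\le C\sum_{u\in\mathbb Z^2}e^{-c_1(s+\sqrt{d(u)})}\le C'e^{-c_1s}.$$
Put $\rho=\omega_{X_s\cup Y_s}$ and $\sigma=\omega_{X_s}\otimes\omega_{Y_s}$. Lemma 5 and (7) give $\|\rho-\sigma\|_1\le e^{-2c's}$ for some $c'>0$ and all large $s$.

*Returning to entropy.* Put $W=(X_s\cap X')\cup(Y_s\cap Y')$ and $Z=(X_s\cup Y_s)\setminus W$. Then $|Z|\le M\ell^2$, and
$$I_s=I(X_s\cap X':Y_s\cap Y')+S_\sigma(Z|W)-S_\rho(Z|W).$$
The first term is at most $I_{2s}$. Now (E2) proves (6).

Increase the dyadic number $s_0$ until the errors in (6), summed over dyadic $s\ge s_0$, total at most $1$. Downward induction gives $I_{s_0}\le1$. The sites of $X\cup Y$ outside $X_{s_0}\cup Y_{s_0}$ lie within distance $s_0$ of $\Sigma$. By (1), $I(X:Y)\le1+Cms_0^2$. ∎

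## 4. Cone algebras

### 4.1 Proof of Theorem 1(a)

Since $\mathcal R_X\vee\mathcal R_{X^c}=B(\mathcal H)$, each $\mathcal R_X$ is a factor and the inclusion $\mathcal R_X\subset\mathcal R_{X^c}'$ is irreducible.

Cone algebras are infinite factors; compare [N11, O]. Indeed, if $\mathcal R_\Lambda$ were finite, $\omega$ would approach the trace far inside $\Lambda$ [BR, Corollary 2.6.11]. For a non-scalar self-adjoint one-site matrix $a$, the trace of $a[H,a]$ vanishes, while the tracial variance of $a$ is positive. Moving $a$ along the axis of $\Lambda$ would contradict (G).

We will use the following standard fact.

**(U)** Two normal representations of a factor on separable Hilbert spaces are unitarily equivalent if both have infinite commutant.

For the cones in (a), apply Theorem 6 with $\Sigma$ their apex. This gives $I(\Lambda_1:\Lambda_2)<\infty$. By (E1), the restriction of $\omega$ to $\mathfrak A_{\Lambda_1\cup\Lambda_2}$ is at norm distance less than $2$ from the product of its marginals. These two factor states are therefore not disjoint, so they are quasi-equivalent. Hence $ab\mapsto a\otimes b$ extends to an isomorphism
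$$\mathcal R_{\Lambda_1}\vee\mathcal R_{\Lambda_2}\cong\mathcal R_{\Lambda_1}\mathbin{\bar\otimes}\mathcal R_{\Lambda_2}. \tag{8}$$
Both commutants contain cone algebras. By (U), a unitary $U:\mathcal H\to\mathcal H\otimes\mathcal H$ implements (8). Take $\mathcal F=U^*(B(\mathcal H)\otimes1)U$. ∎

### 4.2 The entropic defect

For sets $X\subset X'$ with finite difference, put
$$\delta[X,X']=S(X'\setminus X\,|\,X)+S(X'\setminus X\,|\,X'^c)\ge0.$$
The chain rule gives, for $X\subset X'\subset X''$,
$$\delta[X,X'']=\delta[X,X']+\delta[X',X'']. \tag{9}$$
For finite $N$, define
$$\delta(N;X)=\delta[X\setminus N,X\cup N]=S(N|X\setminus N)+S(N|X^c\setminus N).$$
By (9), this increases with $N$. Put $\delta(X)=\sup_N\delta(N;X)$, and note that $\delta(X)=\delta(X^c)$.

**Proposition 7.** *For $X$ as in Theorem* 1(b), *$\delta(X)\le(m+2)K(m,1/4)$.*

*Proof.* Take the apex as origin. Sites on a ray may be assigned to either adjacent wedge. Let $N$ be the disc of radius $n$, and let $\Sigma$ consist of the $m$ points where its boundary meets the rays. Let $P_i$ be the set of sites $z$ in wedge $i$ with
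$$\big||z|-n\big|\le d(z)/2.$$
These sites satisfy $|z|\le3n$, so $P_i$ is finite. Apply Lemma 3 with $B=X\setminus N$ and $D=X^c\setminus N$.

A site $x\notin P$ is farther than $d(x)/2$ from the circle. Thus Theorem 6 applies to the pairs $(N\setminus P,\,N^c)$ and $((N\cup P)^c,\,N)$.

If $x\in P_i$ and $y$ lies in another wedge, the segment from $x$ to $y$ meets a ray at some point $u$. Then
$$d(x)\le|x-u|+\big||u|-n\big|\le2|x-u|+d(x)/2.$$
Hence $|x-y|\ge d(x)/4$, and Theorem 6 also bounds each term of $T$. Let $n\to\infty$. ∎

### 4.3 Proof of Theorem 1(b)

We recall standard subfactor theory [Ha, Ko, Lo, LR]. Let $\mathcal N\subset\mathcal M$ be an irreducible inclusion of infinite factors on a separable Hilbert space.

- **(S1)** There is at most one normal conditional expectation $E:\mathcal M\to\mathcal N$, and it is faithful. The index $\mu$ is finite exactly when there are normal expectations both $\mathcal M\to\mathcal N$ and $\mathcal N'\to\mathcal M'$. The two inclusions have the same index. When $E$ exists, $\mu$ is the least constant with $x\le\mu E(x)$ for all $x\ge0$.
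- **(S2)** If $\mu<\infty$, there is $g\in\mathcal M$ with $E(gg^*)=1$ and $g^*g=\mu$. Call any such element a *generator*. It satisfies $x=E(xg^*)g$ for all $x\in\mathcal M$. Two generators differ by left multiplication by a unitary of $\mathcal N$.
- **(S3)** The formula $\theta_g(x)=E(gxg^*)$ defines the dual canonical endomorphism of $\mathcal N$, and $gx=\theta_g(x)g$. It has dimension $\mu$ and is a finite sum of irreducible endomorphisms of finite index. Such an endomorphism $\lambda$ occurs in it with multiplicity
$$\dim\{w\in\mathcal M:wx=\lambda(x)w\text{ for all }x\in\mathcal N\}.$$

The case $\delta(X)=0$ of the next lemma is the criterion of [LvL], and the use of recovery maps comes from that work.

**Lemma 8.** *Suppose $\mathcal R_X$ is infinite and $\delta=\delta(X)<\infty$. Then $\mathcal R_X\subset\mathcal R_{X^c}'$ has index at most $2e^\delta$. If $\delta=0$, the two algebras are equal.*

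*Proof.* Put $\mathcal M=\mathcal R_{X^c}'$. Given a finite $N$ and $\epsilon>0$, choose a finite $F\supset N$ such that
$$S(N|B)+S(N|D)\le\delta+\epsilon,\qquad B=(X\cap F)\setminus N,\quad D=(X^c\cap F)\setminus N.$$
By purity, the left side is $I(N:F^c|B)$. Since $\Omega$ has finite Schmidt rank across $F$, (E3) applies. The dual of the recovery channel is a unital completely positive $\mathfrak A_N$-bimodule map
$$\Psi_N:\mathfrak A_D'\to\mathfrak A_{N\cup B},\qquad\|\omega-\omega\circ\Psi_N\|\le2\sqrt{1-e^{-\delta-\epsilon}}.$$
By the bimodule property, the same bound holds for the vector state of $u\Omega$, for every unitary $u\in\mathfrak A_N$. The algebra $\mathcal M$ lies in $\mathfrak A_D'$ and commutes with $\mathfrak A_{N\setminus X}$, so $\Psi_N(\mathcal M)\subset\mathfrak A_X$.

Let $N\uparrow\mathbb Z^2$ and $\epsilon\downarrow0$, and take a point-ultraweak cluster point $\Psi:\mathcal M\to\mathcal R_X$. It is a unital completely positive $\mathfrak A_X$-bimodule map. The vectors $u\Omega$, with $u$ a local unitary, are dense in the unit sphere. Hence every vector state $\omega_\xi$ satisfies, on $\mathcal M$,
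$$\|\omega_\xi-\omega_\xi\circ\Psi\|\le2\sqrt{1-e^{-\delta}}\le2-e^{-\delta}. \tag{10}$$
If $\delta=0$, then $\Psi$ is the identity, so $\mathcal M=\mathcal R_X$.

In general, let $\Psi_{\rm n}$ be the normal part of $\Psi$. Taking normal parts commutes with multiplication by fixed operators. Thus $\Psi_{\rm n}$ is a bimodule map over $\mathfrak A_X$ and, by normality, over $\mathcal R_X$. It follows that $\Psi_{\rm n}(1)=t1$ for some $t\in[0,1]$. The left side of (10) equals
$$\|\omega_\xi-\omega_\xi\circ\Psi_{\rm n}\|+1-t.$$
So $t>0$, and $E=\Psi_{\rm n}/t$ is a normal conditional expectation. The same argument applies to $X^c$. By (S1), the index $\mu$ is finite.

For a generator $g$, the projection $e=gg^*/\mu$ has $E(e)=1/\mu$. Choose $\xi$ in its range, and evaluate $\omega_\xi-t\,\omega_\xi\circ E$ on $2e-1$. This shows that the left side of (10) is at least $2-2t/\mu$. Therefore $\mu\le2e^\delta$. ∎

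Proposition 7 and Lemma 8 prove (b).

### 4.4 Proof of Theorem 1(c)

Fix a cone $\Lambda$ and a finite set $N$. Let $\Lambda_\epsilon$ be $\Lambda$ widened by the angle $\epsilon$ on each side. We first show that
$$S(N|\Lambda_\epsilon\setminus N)+S(N|\Lambda^c\setminus N)\le0. \tag{11}$$

Choose a long period vector $e$ of $\omega$, nearly parallel to the axis, such that
$$(\Lambda\cup N)+e\subset\Lambda\setminus N.$$
Fix $k\ge1$. Choose a finite set $F$ containing the finite sets $N+je$ and $\Lambda\setminus(\Lambda_\epsilon+je)$ for $1\le j\le k$. Put
$$X_j^+=\big((\Lambda\cup N)+je\big)\cup(\Lambda\setminus F),\qquad X_j^-=\big((\Lambda\setminus N)+je\big)\cup(\Lambda\setminus F).$$
These sets form a chain with finite differences,
$$\Lambda\supset X_1^+\supset X_1^-\supset X_2^+\supset\dots\supset X_k^-\supset\Lambda\setminus F.$$
By (9), $\sum_j\delta[X_j^-,X_j^+]\le\delta(\Lambda)$. Moreover,
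$$X_j^+\setminus X_j^-=N+je,\qquad X_j^-\subset(\Lambda_\epsilon\setminus N)+je,\qquad(X_j^+)^c\subset(\Lambda^c\setminus N)+je.$$
By periodicity and strong subadditivity, each of the $k$ summands is at least the left side of (11). Since $k$ is arbitrary and $\delta(\Lambda)<\infty$, (11) follows.

Consequently,
$$0\le\delta(N;\Lambda)\le S(N|\Lambda\setminus N)-S(N|\Lambda_\epsilon\setminus N)$$
for every small $\epsilon>0$. As in [L+], we finish by monotonicity in the angle. For a fixed apex and axis, $S(N|\Lambda\setminus N)$ is monotone in the opening angle, so it is continuous outside a countable set. There are only countably many finite sets $N$. Thus $\delta(\Lambda)=0$ for all but countably many angles, and Lemma 8 gives (HD). ∎

## 5. Proof of Theorem 1(d)

### 5.1 Reduction to a net on the circle

Assume (HD), and fix an apex outside $\mathbb Z^2$. Equality in $\mathcal R_\Lambda\subset\mathcal R_{\Lambda^c}'$ is tested by the norms of the restrictions of countably many normal functionals. These norms are monotone in each bounding direction, hence measurable. By Fubini's theorem, duality holds for almost every pair of directions.

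A sequence of independent uniform directions therefore gives, almost surely, a countable dense set $\Theta$ such that every cone bounded by directions in $\Theta$ satisfies duality. Almost surely, none of these rays contains a site. Fix such a set $\Theta$. It can be chosen to contain almost any given quadruple of directions.

An *interval* will mean an arc with distinct endpoints in $\Theta$, identified with its cone. Write $A'$ for the complementary interval, so that $\mathcal R_A'=\mathcal R_{A'}$. A pair $(A,C)$ is *separated* if the two closures are disjoint. Let $B,D$ be the intervals between them, and put
$$\mathcal N=\mathcal R_A\vee\mathcal R_C\ \subset\ \mathcal M=(\mathcal R_B\vee\mathcal R_D)'.$$
This inclusion is irreducible and has finite index $\mu(A,C)=\mu(B,D)$. Write $E$ for its expectation, and $j:\mathcal N\to\mathcal R_A\mathbin{\bar\otimes}\mathcal R_C$ for the isomorphism (8). Duality gives
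$$\mathcal M\cap\mathcal R_A'=\mathcal R_C. \tag{12}$$

A nonzero representation on a separable space is a sector exactly when its restriction to each $\mathfrak A_I$, with $I$ an interval, extends normally to $\mathcal R_I$. Indeed, the complement of a cone lies in an interval up to finitely many sites, and (U) turns normality into unitary equivalence. In particular, nonzero subrepresentations of sectors are sectors.

We recall the braided structure of [N11, O]; see also [B+]. A sector on $\mathcal H$ is *localized in $A$* if it is the identity on $\mathfrak A_{A'}$. By duality, it extends to a normal endomorphism of $\mathcal R_I$ for every interval $I\supset A$. Intertwiners between sectors localized in $A$ are exactly their intertwiners as endomorphisms of $\mathcal R_A$.

After a forbidden direction is fixed, the tensor product is composition. The unitary braiding $\varepsilon$ is natural, and $\varepsilon(\rho,\sigma)=1$ when $\rho$ is localized before $\sigma$ in the order starting from the forbidden direction.

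### 5.2 Finiteness and semisimplicity

Fix a separated pair $(A,C)$. Given a sector $\rho$ localized in $A$, choose an equivalent $\rho'$ localized in $C$ and a unitary *transporter* $V$ with $V\rho(\cdot)V^*=\rho'$. Both sectors are the identity on $B\cup D$, so $V\in\mathcal M$. Also
$$V\rho(a)V^*=a\quad(a\in\mathcal R_A),\qquad VcV^*=\rho'(c)\quad(c\in\mathcal R_C). \tag{13}$$

**Lemma 9.** *Every irreducible sector $\rho$ has finite index. For an irreducible finite-index endomorphism $\sigma$ of $\mathcal R_C$, the endomorphism $\rho\otimes\sigma$ of $\mathcal N$ occurs in $\theta_g$ once if $\sigma\cong\overline{\rho'}$, and otherwise not at all. In particular, there are finitely many classes of irreducible sectors.*

*Proof.* By (13), the algebra $\mathcal P=V\mathcal R_AV^*\subset\mathcal M$ contains $\mathcal R_A$ and commutes with $\rho'(\mathcal R_C)$. Since $\rho'$ is irreducible, (8) gives
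$$E(\mathcal P)\subset\mathcal N\cap\rho'(\mathcal R_C)'=\mathcal R_A.$$
By (S1), the inclusion $\mathcal R_A\subset\mathcal P$ has index at most $\mu(A,C)$. It is conjugate by $V$ to $\rho(\mathcal R_A)\subset\mathcal R_A$. The same argument applies to $\rho'$.

Suppose $w\in\mathcal M$ satisfies $wx=(\rho\otimes\sigma)(x)w$ for all $x\in\mathcal N$. By (12) and (13), this is equivalent to
$$Vw\in\mathcal R_C,\qquad(Vw)c=\rho'\sigma(c)\,(Vw)\quad(c\in\mathcal R_C).$$
By (S3), the multiplicity is $\dim\operatorname{Hom}(\mathrm{id},\rho'\sigma)$, which has the stated value. Inequivalent sectors $\rho$ give inequivalent summands $\rho\otimes\overline{\rho'}$, and $\theta_g$ has only finitely many summands. ∎

At this point $\overline{\rho'}$ is only an endomorphism of $\mathcal R_C$. We show in §5.3 that it defines a sector.

**Lemma 10.** *Every sector $\pi$ is a direct sum of irreducible sectors.*

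*Proof.* We use the disintegration argument of [KLM]. For each pair of intervals with $\overline I\subset\operatorname{int}I_1$, choose a type I factor $\mathcal R_I\subset\mathcal F\subset\mathcal R_{I_1}$, using (a) and duality. Let $\mathcal K(\mathcal F)$ be its ideal of compact operators. The normal extension of $\pi$ to $\mathcal R_{I_1}$ represents this ideal non-degenerately.

These countably many images, together with $\pi(\mathfrak A)$, generate a separable $C^*$-subalgebra of $\pi(\mathfrak A)''$. Disintegrate it over a maximal abelian subalgebra of $\pi(\mathfrak A)'$. This gives $\pi=\int^\oplus\pi_t$, with $\pi_t$ irreducible almost everywhere.

Almost every fibre is non-degenerate on every $\mathcal K(\mathcal F)$, and so extends to a normal representation of $\mathcal F$. This extension agrees with $\pi_t$ on $\mathfrak A_I$, because $\mathfrak A_I\,\mathcal K(\mathcal F)\subset\mathcal K(\mathcal F)$. Hence almost every $\pi_t$ is a sector. By Lemma 9 only finitely many classes occur, so the integral is a direct sum of multiples of them. ∎

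### 5.3 A sector containing all anyons

**Lemma 11.** *If $A_0\subset A$ and $C_0\subset C$, every generator for $(A_0,C_0)$ is a generator for $(A,C)$.*

*Proof.* It suffices to move one endpoint. So let $C_0=C$ and $A=A_0\cup A_1$, with $A_1$ adjacent to $B$. Let $\mathcal N_0\subset\mathcal M_0$ be the inclusion for $(A_0,C)$. By definition, $\mathcal M_0=\mathcal M\cap\mathcal R_{A_1}'$. By duality and (8), $\mathcal N_0=\mathcal N\cap\mathcal R_{A_1}'$.

Thus $E$ restricts to the expectation $\mathcal M_0\to\mathcal N_0$, and (S1) gives $\mu(A_0,C)\le\mu(A,C)$. The same monotonicity for the complementary intervals gives
$$\mu(A,C)=\mu(B,D)\le\mu(B\cup A_1,D)=\mu(A_0,C).$$
The indices are therefore equal, and both equations defining a generator are preserved. ∎

Given a separated pair $(A,C)$ and a generator $g$, define a representation of $\mathfrak A=\mathfrak A_A\otimes\mathfrak A_{A'}$ on $\mathcal H\otimes\mathcal H$ by
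$$\Pi(ab)=j(\theta_g(a))\,(b\otimes1),\qquad a\in\mathfrak A_A,\ b\in\mathfrak A_{A'}.$$

**Lemma 12.** *The class of $\Pi$ is independent of $A$, $C$ and $g$, and $\Pi$ is a sector.*

*Proof.* Replacing $g$ by $ug$, with $u\in\mathcal N$ unitary, conjugates $\Pi$ by $j(u)$.

Suppose $g$ is a generator for a smaller pair $(A_0,C_0)$. It commutes with $\mathfrak A_{A\setminus A_0}$, so $\theta_g$ is the identity there. By Lemma 11 and its proof, the two pairs then define the same representation $\Pi$.

Any two separated pairs are joined by a finite chain in which consecutive pairs are nested. To build one, shrink both intervals and move them around the circle in small steps, alternately enlarging and shrinking. This proves independence.

The definition shows that $\Pi$ is normal on $\mathfrak A_{A'}$. Since $A$ is now arbitrary, $\Pi$ is a sector. ∎

**Conjugates.** Let $\rho$ be an irreducible sector. By Lemma 9, there is an isometry $s\in\mathcal N$ with $s\,\overline{\rho'}(c)=\theta_g(c)s$ for $c\in\mathcal R_C$. Hence the representation
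$$cb\mapsto\overline{\rho'}(c)\,b,\qquad c\in\mathfrak A_C,\ b\in\mathfrak A_{C'},$$
is contained in the representation $\Pi$ built from the pair $(C,A)$. By Lemma 12 it is a sector, and it is localized in $C$. The solutions of the conjugate equations in $\mathcal R_C$ are therefore intertwiners of sectors.

Thus every irreducible sector has a conjugate sector. Products of finite-index endomorphisms have finite index. Together with Lemmas 9 and 10, this shows that the finite direct sums form a unitary braided fusion category.

**Lemma 13.** *The algebra $\mathcal M$ is generated by $\mathcal N$ and one arbitrarily chosen transporter for each class of irreducible sectors. Moreover, $\mu(A,C)=\sum_id(\rho_i)^2$.*

*Proof.* Choose an interval $C_0$ with $\overline{C_0}\subset\operatorname{int}C$, a type I factor $\mathcal R_{C_0}\subset\mathcal F\subset\mathcal R_C$, and a generator $g$ for $(A,C_0)$. Write $\mathcal F\cong B(\mathcal H_1)$. Then $\Pi$ takes values in $B(\mathcal H)\mathbin{\bar\otimes}\mathcal F$, so it is a multiple of a sector on $\mathcal H\otimes\mathcal H_1$.

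By Lemma 10, this sector is a direct sum of irreducible sectors $\rho_k$, which we take among the chosen representatives localized in $A$. Let $T_k:\mathcal H\to\mathcal H\otimes\mathcal H_1$ be the corresponding isometries. Fix a unit vector $\xi\in\mathcal H_1$ and put $t_k=T_k(1\otimes\langle\xi|)$. Then
$$t_k(\rho_k(x)\otimes1)=\Pi(x)t_k,\qquad\sum_kt_kt_k^*=1.$$
Taking $x\in\mathfrak A_{A'}$ shows that $t_k\in\mathcal R_A\mathbin{\bar\otimes}\mathcal F$. Through $j$, we may regard $t_k$ as an element of $\mathcal N$. It satisfies
$$t_k\rho_k(a)=\theta_g(a)t_k\qquad(a\in\mathcal R_A). \tag{14}$$

Let $V_k$ be the chosen transporter for $\rho_k$. By (13), (14) and (S3), the element $c_k=V_kt_k^*g\in\mathcal M$ commutes with $\mathcal R_A$. By (12), $c_k\in\mathcal R_C$. Hence
$$g=\sum_kt_kV_k^*c_k$$
lies in the von Neumann algebra generated by $\mathcal N$ and the transporters. Since $\mathcal M=\mathcal Ng$, the first claim follows.

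Now let $\lambda$ be an irreducible summand of $\theta_g$. The centre of $\lambda(\mathcal R_A)'\cap\mathcal N$ commutes with $\lambda(\mathcal R_C)$, and hence with $\lambda(\mathcal N)$. So $\lambda(\mathcal R_A)'\cap\mathcal N$ is a factor. It is infinite because it contains $\lambda(\mathcal R_C)$. The relative commutant $\rho_k(\mathcal R_A)'\cap\mathcal N=\mathcal R_C$ is also an infinite factor.

By (14), for some $k$ there is a nonzero intertwiner in $\mathcal N$ between $\rho_k$ and $\lambda|_{\mathcal R_A}$. The relative commutant of their direct sum in $M_2(\mathcal N)$ is then a factor in which both diagonal projections are infinite. These projections are equivalent, so the two maps are unitarily equivalent in $\mathcal N$.

After conjugation, $\lambda$ equals $\rho_k$ on $\mathcal R_A$ and therefore maps $\mathcal R_C$ into $\mathcal R_C$. That is, $\lambda\cong\rho_k\otimes\sigma$ for some irreducible finite-index $\sigma$. Lemma 9 now gives
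$$\theta_g\cong\bigoplus_i\rho_i\otimes\overline{\rho_i'}.$$
Equivalent objects of a unitary fusion category have equal dimension. Taking dimensions proves the formula. ∎

### 5.4 Non-degeneracy of the braiding

A unitary braided fusion category is modular exactly when the unit is its only irreducible object with trivial double braiding against all objects [R]. Let $\rho$ be such an irreducible object.

Order $A,B,C,D$ around the circle, and put the forbidden direction inside $D$. Localize $\rho$ inside $A$ and $\rho'$ inside $C$, with transporter $V$. For each class of irreducible sectors, choose $\sigma$ localized inside $B$, and $\sigma'$ localized inside $D$ between $C$ and the forbidden direction. Let $W$ be a transporter from $\sigma$ to $\sigma'$. The ordering gives
$$\varepsilon(\rho,\sigma)=\varepsilon(\rho',\sigma')=\varepsilon(\sigma,\rho')=1.$$
Naturality of the braiding then yields
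$$V\rho(W)=W\sigma(V),\qquad\sigma(V)=V\varepsilon(\sigma,\rho).$$
By duality, $W$ belongs to the algebra of an interval that avoids both $A$ and the forbidden direction. So $\rho(W)=W$, and
$$VW=WV\,\varepsilon(\sigma,\rho)\varepsilon(\rho,\sigma)=WV.$$

Apply Lemma 13 to the pair $(B,D)$. It says that these unitaries $W$, together with $\mathcal R_B\vee\mathcal R_D$, generate $\mathcal N'$. Since $V$ commutes with all of them, $V\in\mathcal N\cong\mathcal R_A\mathbin{\bar\otimes}\mathcal R_C$.

Some normal functional $\varphi$ on $\mathcal R_C$ has $t=(\mathrm{id}\otimes\varphi)(V)\ne0$. By (13), $t\rho(a)=at$ for all $a\in\mathcal R_A$. As $\rho$ is irreducible, $\rho\cong\mathrm{id}$. This completes the proof of Theorem 1. ∎

## 6. Proof of Corollary 2

We use the following special case of [OA1, Theorem 1.1 and the proposition "A sublinear collar bound" in §9]. The latter is restated in [OA2, §3.1]; we take the template to be a square and the cut to be the whole domain.

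> Let a Hamiltonian on a finite domain $\Gamma\subset\mathbb Z^2$ have local dimension $q$, graph range $r$, terms of norm at most $J$, a unique ground state, and gap at least $\gamma$. There are constants $C,n_0,\epsilon_0>0$, depending only on $q,r,J,\gamma$, such that every square $Q\subset\Gamma$ of side $n\ge n_0$ satisfies
> $$S(Q)\le Cn,\qquad I\big(Q:\Gamma\setminus Q^{+Cn^{1-\epsilon_0}}\big)\le Cn^{1-\epsilon_0}.$$

For fixed $\epsilon$ and large $n$, the second bound also holds with the larger collar $Q^{+\epsilon n}$. By purity of the finite-volume ground state, its left side is then the entropy combination in (AL). This involves only a fixed finite marginal, so it passes to weak$^*$ limits. Hence a uniformly gapped limit satisfies (AL), with constants and rates depending only on $q,r,J,\gamma$.

Along a subsequence the interactions converge term by term, and the finite-volume gap inequality converges to (G).

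Suppose instead that the limit is $\omega\otimes\omega'$. Then $\omega$ satisfies (G) for the interaction $(\mathrm{id}\otimes\omega')\Phi$. It also satisfies (AL), because both quantities in (AL) are nonnegative and additive under tensor products.

In either case, Theorem 1(c) gives duality and (d) gives modularity. Part (b), with $m=4$, bounds $\sum_id(\rho_i)^2$. ∎
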